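\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,booktabs,hyperref}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{setup}[thm]{Setup}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eul}{\operatorname{eul}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\mov}{\mathrm{mov}}
\renewcommand{\P}{\mathbb{P}}
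\renewcommand{\O}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\g}{\mathfrak{g}}

\begin{document}
\title{Quadratic instanton numbers of the quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define and compute a quadratically enriched count of rational curves of every degree on a quintic threefold. The count is the class of a Serre duality form on the space of stable maps, and multiple covers of rigid curves contribute nothing to it. In degree $d$ it equals $r_d\langle1\rangle+\frac{n_d-r_d}{2}\mb H$, where $n_d$ is the instanton number of Candelas, de la Ossa, Green and Parkes and $r_d$ is Walcher's real instanton number. When the rational curves are rigid, this gives a weighted count of actual curves over an arbitrary field. For $d=1$ the weights are Segre indices.
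\end{abstract}

\maketitle

\section{Introduction}
The results are stated first. Their history is in Section~\ref{sec:motivation}, and a sketch of the proof is in Section~\ref{sec:ideas}.

Espreafico, McKean and Pauli \cite{EMP} identified the weights in the enriched count of lines on a hypersurface. On the quintic threefold, the lines are the first term of an infinite sequence of counts, which mirror symmetry computes over $\C$ and over $\R$. We enrich the whole sequence and compute it exactly in the Grothendieck--Witt ring.

\begin{setup}
Let $X=\mb V(F)\subset\P^4_k$ be a quintic. Let $M_d=\overline M_{0,0}(\P^4,d)$ be the stack of genus zero stable maps $f:C\to\P^4$ of degree $d$, and let $E_d$ be the vector bundle with fibers $H^0(C,f^*\O(5))$. The dimension of $M_d$ and the rank of $E_d$ both equal $5d+1$. The form $F$ defines a section $\sigma_F$ of $E_d$, whose zeros are the stable maps to $X$.

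We construct a relative orientation $L^{\otimes2}\cong\omega_{M_d}\otimes\det E_d$ over $\Z$. Let $\K_F$ be the Koszul complex of $\sigma_F$, tensored with $L$. If $\operatorname{char}k=0$, Serre duality gives a non-degenerate graded symmetric form on its cohomology. The \emph{quadratic instanton number} of $X$ is the class of this form,
\[\I_d(X):=[H^*(M_d,\K_F)]\in\GW(k).\]

Define power series $I_j(z)$ and $q(z)$ by
\[\sum_{d\geq0}z^d\,\frac{\prod_{j=1}^{5d}(5\epsilon+j)}{\prod_{j=1}^d(\epsilon+j)^5}=I_0+I_1\epsilon+I_2\epsilon^2+\cdots,\qquad q=z\exp(I_1/I_0).\]
The complex and real instanton numbers $n_d$ and $r_d$ are determined by
\begin{equation}\label{eq:mirror}
\sum_{d,m\geq1}\frac{d\,n_d}{m^2}\,q^{md}=5\left(\frac{I_2}{I_0}-\frac{I_1^2}{2I_0^2}\right),\qquad
\sum_{d,m\text{ odd}}\frac{r_d}{m^2}\,q^{md/2}=\frac1{I_0}\sum_{d\text{ odd}}\frac{(5d)!!}{(d!!)^5}\,z^{d/2},
\end{equation}
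together with $r_d=0$ for even $d$.
\end{setup}

\begin{thm}[Main Theorem]\label{thm:main}
Let $X$ be any quintic threefold over a field $k$ of characteristic $0$. For every $d\geq1$,
\[\I_d(X)=r_d\langle1\rangle+\frac{n_d-r_d}{2}\,\mb H\quad\text{in }\GW(k).\]
\end{thm}

The definition of $\I_d(X)$ makes no correction for multiple covers, and none is needed. Call a smooth quintic \emph{$d$-rigid} if every genus zero stable map of degree $d$ to $X_{\bar k}$ factors through an immersion $\P^1\to X_{\bar k}$ with normal bundle $\O(-1)^{\oplus2}$. Each rational curve $C$ of degree $d$ on such a quintic has a weight $\alpha_C\in k(C)^\times/(k(C)^\times)^2$, where $k(C)$ is its field of definition. For a parameterized curve this weight is the explicit determinant \eqref{eq:weight}.

\begin{thm}\label{thm:count}
Let $k$ be any field, and let $X$ be a $d$-rigid quintic over $k$. Then
\[\sum_C\Tr_{k(C)/k}\langle\alpha_C\rangle=r_d\langle1\rangle+\frac{n_d-r_d}{2}\,\mb H\quad\text{in }\GW(k),\]
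where $C$ runs over the closed points of the scheme of rational curves of degree $d$ on $X$.
\end{thm}

In characteristic $0$, a general quintic is $d$-rigid for $d\leq9$ and for $d=11$; see \cite{JK96,Cot05,Cot12}, and \cite[\S9.2]{CK99} for the nodal plane quintics. Beyond this range rigidity is tied to the Clemens conjecture, which we do not address. Theorem~\ref{thm:main} needs no such hypothesis. Table~\ref{tab:values} lists the first values.

\begin{table}[h]
\centering
\begin{tabular}{cl}
\toprule
$d$&$\I_d(X)$\\
\midrule
1&$15\langle1\rangle+1430\,\mb H$\\
2&$304625\,\mb H$\\
3&$765\langle1\rangle+158602805\,\mb H$\\
4&$121233765000\,\mb H$\\
5&$544125\langle1\rangle+114652944171750\,\mb H$\\
\bottomrule
\end{tabular}
\medskip
\caption{Quadratic instanton numbers of the quintic}\label{tab:values}
\end{table}

\subsection{Motivation}\label{sec:motivation}

\subsubsection{The complex and real stories}
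The Gromov--Witten invariants $N_d=\int_{M_d}c_{5d+1}(E_d)$ are rational numbers. They do not count curves directly, because the $m$-fold covers of a rigid curve contribute $1/m^3$ \cite{AM93,Man95}. The mirror theorem, predicted in \cite{CdOGP} and proved in \cite{Giv96,LLY97}, says that
\begin{equation}\label{eq:complex mirror}
N_d=\sum_{m\mid d}m^{-3}\,n_{d/m}.
\end{equation}
Walcher \cite{Wal07} predicted a real analog, which was proved by Pandharipande, Solomon and Walcher. For odd $d$, let $N^\R_d$ be half of their disk invariant $N_d^{\mathrm{disk}}$. Then \cite[Theorem~1]{PSW08} says that
\begin{equation}\label{eq:real mirror}
N_d^\R=\sum_{m\mid d}m^{-2}\,r_{d/m}.
\end{equation}
For example, $r_1=15$ is the signed count of real lines, whose signs were described geometrically by Finashin and Kharlamov \cite{FK21}.

\subsubsection{The arithmetic story}
Kass and Wickelgren \cite{KW21} enriched the count of lines on a cubic surface. Levine \cite{Lev19} computed the enriched count of lines on the quintic. Its weights were interpreted by Pauli \cite{Pau22}, and for hypersurfaces of every dimension in \cite{EMP}. Rational curves of arbitrary degree have been counted on del Pezzo surfaces by Kass, Levine, Solomon and Wickelgren \cite{KLSW}.

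On the quintic, the furthest result known to us is the count of twisted cubics by Levine and Pauli \cite{LP22}. They use a smooth component of the Hilbert scheme and obtain rank $317206375$ and signature $765$. Their answer contains undetermined multiples of the torsion classes $\langle2\rangle-1$, $\langle3\rangle-1$ and $\langle6\rangle-1$. Espreafico and Walcher \cite{EW23} proposed arithmetic refinements of certain Gopakumar--Vafa invariants by way of motivic invariants, and observed that the complex and real counts determine them in their examples.

In higher degree one must work with the stack $M_d$, and two difficulties appear. The first is that the multiple cover formulas have denominators, while inverting $2$ in $\GW(k)$ leaves only the rank and the signatures. The second concerns torsion. For lines, the count is defined over $\Z$, so its rank and signature determine it \cite{BW23}. That argument does not apply to $M_d$, which is not tame in characteristic $p\leq d$.

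Theorem~\ref{thm:count} therefore says more than the two mirror theorems do. For instance, let $k$ be a finite field of odd characteristic. Consider the curves for which either $[k(C):k]$ is odd and $\alpha_C$ is a non-square, or $[k(C):k]$ is even and $\alpha_C$ is a square. Taking determinants in Theorem~\ref{thm:count} shows that their number is even exactly when $(-1)^{(n_d-r_d)/2}$ is a square in $k$.

\subsection{Ideas behind the proof}\label{sec:ideas}
We use the coherent duality Euler number suggested by Hopkins, Raksit and Serre and developed by Bachmann and Wickelgren \cite{BW23}. It needs no denominators on a stack. The complex $\K_F$ is the virtual structure sheaf twisted by a square root of the virtual canonical bundle, as in the work of Nekrasov and Okounkov \cite{NO16}. Our first observation is that this twist makes every space of multiple covers of a rigid curve acyclic. The proof is a weight estimate in the style of Teleman \cite{Tel00}.

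The rank and the signature are computed by Kawasaki's index theorems. Twisted sectors of spaces of stable maps were analyzed by Givental and Tonita \cite{GT14}, and Chou and Lee \cite{CL23} used them to relate untwisted quantum $K$-invariants to instanton numbers. With our twist, the twisted sectors carry out exactly the M\"obius inversion of \eqref{eq:complex mirror} and \eqref{eq:real mirror}.

It remains to exclude torsion. As in Levine's localization theorem \cite{Lev22}, we use a torus together with an involution $w$ that inverts it. We replace the Serre duality form $b(x,y)$ by $b(x,wy)$, a device modeled on contravariant forms in representation theory (compare \cite{ALTV}). The new form has the same Witt class, and its weight spaces are orthogonal. It can be localized one weight at a time without inverting any integer. Each local term turns out to have a signed permutation matrix as its Gram matrix.

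\subsection{Outline}
\begin{itemize}
\item Section~\ref{sec:local} constructs the orientation and the Euler number, and computes the local index of a rigid curve.
\item Section~\ref{sec:covers} shows that multiple covers contribute zero and that the rank is $n_d$.
\item Section~\ref{sec:signature} shows that the signature is $r_d$.
\item Section~\ref{sec:torsion} shows that there is no torsion, and deduces Theorems~\ref{thm:main} and~\ref{thm:count}.
\end{itemize}

\subsection{Conventions}
The rings $\GW(k)$ and $\W(k)$ are formed from symmetric bilinear forms, and $\mb H=\langle1\rangle+\langle-1\rangle$. An element of $\GW(k)$ is determined by its rank and its class in $\W(k)$. An immersion is an unramified morphism. We write $S_a$ for the binary forms of degree $a$, with ordered basis $u^a,u^{a-1}v,\dots,v^a$, and $\mu(m)$ for the M\"obius function. On any space of stable maps, $\pi$ is the universal curve and $f$ (or $g$) is the universal map. Coherent cohomology is always taken in characteristic $0$.

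\section{The local index}\label{sec:local}
Write $M=M_d$, $E=E_d$ and $\nu=5d+1$. Over $\Z$, the stack $M$ is a smooth proper Artin stack with finite diagonal \cite{AO01}, and $\omega_M$ denotes the determinant of its cotangent complex. Over $\Q$ it is an irreducible Deligne--Mumford stack with projective coarse space \cite{FP97}.

\subsection{The relative orientation}
Let $\mathfrak M$ be the stack of genus zero prestable curves. Let $\delta$ denote its divisor of reducible curves, and also any pullback of this divisor. Put $\lambda_a=\det R\pi_*f^*\O(a)$ and
\[L=(\lambda_1\otimes\lambda_{-1})^{\otimes5}\otimes\O(-\delta).\]

\begin{prop}\label{prop:orientation}
There is an isomorphism $\rho:L^{\otimes2}\to\omega_M\otimes\det E$ over $\Z$. It is unique up to sign.
\end{prop}
\begin{proof}
The complement of $\delta$ in $\mathfrak M$ is $B\mathrm{PGL}_2$, which has trivial Picard group. So $\omega_{\mathfrak M}$ is a power of $\O(\delta)$. At a curve with two components, let $t_1,t_2$ be the characters of the two tangent lines at the node. The deformation space has character $t_1t_2$, and the infinitesimal automorphisms have characters $1,1,t_1^{-1},t_2^{-1}$. Hence $\omega_{\mathfrak M}\cong\O(-2\delta)$, and the Euler sequence gives $\omega_M\cong\lambda_1^{-5}(-2\delta)$.

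In the $K$-theory of $\P^4$, the class $(1-[\O(-1)])^3$ is the structure sheaf of a line. The stable maps that meet a fixed line have codimension $2$ in $M$. Therefore the third differences of the sequence $[\lambda_a]\in\operatorname{Pic}M$ vanish. Since $\lambda_0$ is trivial, we obtain $\det E=\lambda_5\cong\lambda_1^{15}\otimes\lambda_{-1}^{10}$. This proves existence. Uniqueness holds because the only units on $M$ are $\pm1$.
\end{proof}

We fix the sign with coordinates. Let $\mc R\subset S_d^5$ be the scheme over $\Z$ of quintuples with no common zero. Its complement has codimension $4$, so $\mc R$ has trivial Picard group and its units are $\pm1$. The Lie algebra $\g$ of $\Aut(\P^1,\O(d))$ has the $\Z$-basis
\[u\partial_u,\quad v\partial_u,\quad u\partial_v,\quad 1.\]
The pullback of the tangent complex of $M$ to $\mc R$ is $[\g\to S_d^5]$, and the pullback of $E$ is $S_{5d}$. Our ordered bases thus give a generator $\vartheta$ of $\omega_M\otimes\det E$ on $\mc R$. We choose $\rho$ so that $\rho(\ell^2)=\vartheta$ for a generator $\ell$ of $L$ on $\mc R$.

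\subsection{The Euler number}
Let $V$ be a finite-dimensional graded vector space with a perfect graded symmetric pairing $V^i\times V^{-i}\to k$. Its class is
\[[V]=[V^0]+\sum_{i>0}(-1)^i(\dim V^i)\,\mb H\in\GW(k).\]
The next lemma is a version of the argument in \cite[\S2.1]{BW23}. We will use it several times.

\begin{lemma}\label{lem:filtered}
Let $A$ be a complex with a finite decreasing filtration $F^\bullet$, and let $s\in\Z$. Let $A\otimes A\to k$ be a chain map that vanishes on $F^p\otimes F^q$ for $p+q>s$. Suppose that it induces graded symmetric pairings on $H^*(A)$ and on the first page $\mathsf E_1$ of the spectral sequence, and that the pairing on $\mathsf E_1$ is perfect.

If $\mathsf E_1$ is finite-dimensional, then the pairing on $H^*(A)$ is perfect and $[H^*(A)]=[\mathsf E_1]$. The same holds weight by weight if the spectral sequence and its abutment split into mutually orthogonal finite-dimensional weight spaces.
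\end{lemma}
\begin{proof}
The pairing induces pairings $\mathsf E_r^p\times\mathsf E_r^{s-p}\to k$ for which $d_r$ is graded skew-adjoint. If the pairing on $\mathsf E_r$ is perfect, then $\ker d_r=(\operatorname{im}d_r)^\perp$. Passing from a form to $U^\perp/U$, for an isotropic subspace $U$, preserves the Witt class. So $\mathsf E_{r+1}$ is perfect, with the same Witt class and Euler characteristic as $\mathsf E_r$. Finally $\mathsf E_\infty=\operatorname{gr}H^*(A)$. In both $H^*(A)$ and its associated graded, reduction by the isotropic subspace $F^{>s/2}$ leaves the same form $\operatorname{gr}^{s/2}$.
\end{proof}

Serre duality holds on smooth proper Deligne--Mumford stacks with projective coarse space in characteristic $0$ \cite{Nir08}. We normalize the trace so that the class of a rational point $x$ has trace $1/|\Aut x|$. Over $\C$ this is orbifold integration. Exterior multiplication and $\rho$ give a pairing $\K_F\otimes\K_F\to\omega_M[\nu]$.

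\begin{defn}
The \emph{quadratic instanton number} $\I_d(X)$ is the class of the induced pairing on $H^*(M,\K_F)$. The overall sign of this pairing is fixed, as in \cite{BW23}, so that a simple rational zero contributes the class of its Jacobian.
\end{defn}

Filtering by exterior degree and applying Lemma~\ref{lem:filtered} gives
\begin{equation}\label{eq:zero section}
\I_d(X)=[H^*(M,\K_0)],\qquad\text{where }\K_0=\bigoplus_p\Lambda^pE^\vee[p]\otimes L.
\end{equation}
So $\I_d(X)$ is the image of one class $\I_d\in\GW(\Q)$, independent of $X$ and $k$. The pairing couples $\Lambda^p$ with $\Lambda^{\nu-p}$. If $d$ is even, then $\nu$ is odd, and so
\begin{equation}\label{eq:even}
\I_d=0\text{ in }\W(\Q)\qquad\text{for even }d.
\end{equation}

\subsection{Computing the local index}
The complex $\K_F$ is exact away from the zero locus of $\sigma_F$. Its cohomology is therefore an orthogonal sum over the connected components of that locus.

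Let $C$ be an immersed rational curve of degree $d$ on $X$ with normal bundle $\O(-1)^{\oplus2}$. It is a simple zero of $\sigma_F$ with no automorphisms, and $k(C)/k$ is separable. Over any field, define $\alpha_C$ by
\[\det d\sigma_F=\alpha_C\,\rho(\ell^2),\]
where $\ell$ is a generator of the fiber of $L$ at $C$. Since $M$ is a scheme near $C$, the contribution of $C$ to $\I_d(X)$ is $\Tr_{k(C)/k}\langle\alpha_C\rangle$ by the local computation in \cite[\S2]{BW23}.

Suppose that $C$ has a parameterization $\varphi\in S_d^5$ over $k(C)$, as it always does for odd $d$. Choose $\psi_1,\dots,\psi_\nu\in S_d^5$ so that $(u\varphi_u,v\varphi_u,u\varphi_v,\varphi,\psi_1,\dots,\psi_\nu)$ has determinant $1$. Then
\begin{equation}\label{eq:weight}
\alpha_C=\det\left(\sum_{i=0}^4\psi_{j,i}\,\frac{\partial F}{\partial x_i}(\varphi)\right)_{1\leq j\leq\nu},
\end{equation}
where the $\nu$ forms are written in the basis of $S_{5d}$.

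\begin{ex}[Lines]\label{ex:lines}
Let $\varphi=(u,v,0,0,0)$ and $F\equiv x_2P_1+x_3P_2+x_4P_3$ modulo $(x_2,x_3,x_4)^2$. We may take the $\psi_j$ to be the basis vectors of the last three copies of $S_1$. Then $\alpha_C$ is the determinant of $uP_1,vP_1,\dots,uP_3,vP_3$. This is $\det A_{P_1,P_2,P_3}$ in the notation of \cite{EMP}, so on a general quintic the contribution of a line is its Segre index \cite{Pau22,EMP}.
\end{ex}

\section{Multiple covers and the rank}\label{sec:covers}

\subsection{Cohomology and fixed loci}\label{sec:cells}
In this subsection, $M$ is any smooth proper Deligne--Mumford stack with projective coarse space and an action of $\T=\mb G_m$. We replace $\T$ by a finite cover when necessary. The fixed locus $Z$ is smooth, and its normal bundle splits as $N=N_+\oplus N_-$ according to the signs of the weights.

Embed the coarse space equivariantly in a projective space $\P(W)$. Let $S^+_{\geq c}$ and $S^-_{\leq c}$ be the reduced preimages in $M$ of $\P(W_{\geq c})$ and $\P(W_{\leq c})$, where the subscripts restrict the weights. Put $S_c^+=S^+_{\geq c}\smallsetminus S^+_{\geq c+1}$ and $S_c^-=S^-_{\leq c}\smallsetminus S^-_{\leq c-1}$. The Bia{\l}ynicki-Birula theorem for stacks \cite{Opr06}, \cite[\S5]{AHR20} says that $S_c^\pm$ is an affine space fibration over the part of $Z$ lying over $\P(W_c)$. Its relative tangent bundle along $Z$ is $N_\pm$. Define
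\[\mc N_\pm=\Sym(N_\pm^\vee)\otimes\Gamma(N_\mp)\otimes\det N_\mp[-\rk N_\mp],\]
where $\Gamma(N_\mp)$ is the graded dual of $\Sym(N_\mp^\vee)$.

\begin{lemma}\label{lem:cells}
Let $\K$ be an equivariant graded vector bundle on $M$. There are two spectral sequences of $\T$-modules with finite-dimensional weight spaces,
\[H^*(Z,\K\otimes\mc N_+)\Longrightarrow\bigoplus_cH^*_{S_c^+}(\K)\Longrightarrow H^*(M,\K).\]
\end{lemma}
\begin{proof}
The second comes from filtering by the supports $S^+_{\geq c}$. For the first, take \'etale coordinates in which $S=S_c^+$ is $\{x_-=0\}$ and $Z$ is $\{x_+=x_-=0\}$. The local cohomology of $\K$ along $S$ is concentrated in degree $\rk N_-$. It is built from the Laurent monomials $x_+^Ix_-^{-J}$, where $I\geq0$ and all entries of $J$ are positive. Give such a monomial the \emph{order} $|I|-|J|+\rk N_-$.

The filtration by order is intrinsic. Indeed, its $p$-th step is the sum over $j$ of the $(p+j)$-th power of the ideal of $Z$ times the sections killed by the $(j+1)$-st power of the ideal of $S$. Push forward along the affine map $S\to Z$. The resulting sheaf is graded by weights, the filtration is finite in each weight, and the associated graded sheaf is $\K|_Z\otimes\mc N_+$.
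\end{proof}

\subsection{Multiple covers are acyclic}
Let $M'_m=\overline M_{0,0}(\P^1,m)$ and $E'_m=R^1\pi_*f^*\O(-1)^{\oplus2}$. The dimension of $M'_m$ and the rank of $E_m'$ both equal $2m-2$. In the $K$-theory of $\P^1$ we have $[\O(2)]+2[\O(-1)]=3[\O]$. It follows that
\begin{equation}\label{eq:local orientation}
\omega_{M'_m}\otimes\det E'_m\cong\O(-2\delta).
\end{equation}
This isomorphism is $\SL_2$-equivariant, since $\SL_2$ has no non-trivial characters.

\begin{prop}\label{prop:acyclic}
If $m\geq2$, then $H^*(M'_m,\Lambda^pE_m'^{\,\vee}(-\delta))=0$ for all $p$.
\end{prop}
\begin{proof}
Let $\T$ be the diagonal torus of $\SL_2$. At the two fixed points of $\P^1$, its weights are $\pm2$ on the tangent line and $\pm1$ on $\O(-1)$. We allow fractional weights. For a representation $V$, let $|V|$ be the sum of the absolute values of its weights. This is additive in exact sequences.

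Consider a fixed map $f:C\to\P^1$, and let $E'=E'_+\oplus E'_0\oplus E'_-$ be the fiber of $E_m'$ there. The weights of $\Lambda^pE'^\vee$ are at most $|E'_-|$, and those of $\mc N_+$ are at most $-|N_-|$. By \eqref{eq:local orientation}, the weight of $\O(-\delta)$ is $\frac12(|E'_+|-|E'_-|-|N_+|+|N_-|)$. So all weights of $\Lambda^pE'^\vee(-\delta)\otimes\mc N_+$ are at most $\frac12(|E'|-|N|)$. The weights of $E'$ lie in $[-1,1]$, so $|E'|\leq2m-2$.

We claim that $|N|\geq2m$. Suppose that $C$ has $s$ non-contracted components. Each is a cover of some degree $a$, totally ramified at two \emph{ends}. The sections of $f^*T_{\P^1}$ on it have weights $2j/a$ for $-a\leq j\leq a$, which contribute $2(a+1)$. Gluing imposes $s-1$ conditions of weight $\pm2$. Hence $|H^0(C,f^*T_{\P^1})|=2m+2$. Now use the exact sequence
\[0\to\operatorname{aut}(C)\to H^0(C,f^*T_{\P^1})\to T_fM'_m\to\operatorname{def}(C)\to0.\]
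An end that is not a node contributes $2/a$ to $|\operatorname{aut}(C)|$. An end that is a node contributes $2/a$ to $|\operatorname{def}(C)|$, because two ends meeting at a node have tangent weights of the same sign. If $s\geq2$, each non-contracted component has at least one nodal end, so $|N|\geq2m+2$. If $s=1$, then $|N|=2m+2-4/m\geq2m$.

By Lemma~\ref{lem:cells}, every weight of the cohomology is negative. A representation of $\SL_2$ with this property is zero.
\end{proof}

\begin{cor}\label{cor:covers}
Let $k$ be algebraically closed of characteristic $0$, let $X$ be smooth, and let $m\geq2$. Let $\varphi:\P^1\to X$ be an immersion of degree $e=d/m$ with normal bundle $N_\varphi\cong\O(-1)^{\oplus2}$. Then $g\mapsto\varphi\circ g$ identifies $M'_m$ with a connected component of the zero locus of $\sigma_F$. This component contributes zero to $H^*(M,\K_F)$.
\end{cor}
\begin{proof}
The immersion $\varphi$ is birational onto its image, so $g\mapsto\varphi\circ g$ is a closed immersion. We have $H^0(g^*N_\varphi)=0$ and $H^1(g^*T_{\P^1})=0$. So the zero locus has the same tangent spaces as the smooth stack $M'_m$, which is therefore a connected component. Moreover, the cokernel of $d\sigma_F$ along it is $R^1\pi_*g^*N_\varphi=E'_m$.

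The cohomology sheaves of $\K_F$ on this component are thus $\Lambda^pE_m'^{\,\vee}\otimes L$. Since $[\O(e)]+[\O(-e)]=2[\O]$ on $\P^1$, the bundle $\lambda_1\otimes\lambda_{-1}$ is trivial there and $L$ restricts to $\O(-\delta)$. Proposition~\ref{prop:acyclic} now applies.
\end{proof}

\subsection{The rank}

\begin{prop}\label{prop:rank}
The rank of $\I_d$ is $n_d$.
\end{prop}
\begin{proof}
We work over $\C$ and treat two families at once: $(M_d,E_d,L)$ and $(M'_d,E'_d,\O(-\delta))$. We use unprimed letters for either family. Put
\[\chi_d=\sum_p(-1)^p\chi(M_d,\Lambda^pE_d^\vee\otimes L),\qquad\kappa_d=\int_{M_d}c_{\mathrm{top}}(E_d).\]
We claim that there are numbers $b_m$, the same for both families, such that
\begin{equation}\label{eq:universal}
\chi_d=\sum_{m\mid d}b_m\,\kappa_{d/m}.
\end{equation}

The Kawasaki--Riemann--Roch formula \cite{Kaw79,Toe99} expresses $\chi_d$ as an integral over the inertia stack, whose points are pairs $(f,h)$ with $h\in\Aut f$. Split $T=T_{M_d}$ and $E=E_d$ into $h$-fixed and moving parts. The integrand is $c_{\mathrm{top}}(E^h)\,\beta$, where
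\[\beta=\ch_h(L)\,\frac{\ch_h\Lambda_{-1}(E^{\mov})^\vee}{\ch_h\Lambda_{-1}(T^{\mov})^\vee}\,\frac{\operatorname{Td}(T^h)}{\operatorname{Td}(E^h)}.\]
The class $\beta$ depends only on $L$ and on $T-E$, with their actions of $h$.

Stabilizing the quotient map on $C/\langle h\rangle$ defines a morphism $p$ from the inertia stack to $\coprod_eM_e$. Taking invariants in the cohomology of $C$ gives $E^h=p^*E_e$. The rank of $E_e$ is the dimension of $M_e$. So the components lying over $M_e$ contribute $\kappa_e$ times the integral of $\beta$ over a general fiber of $p$.

Take the fiber over a general map $\varphi$, with domain $D\cong\P^1$. It is empty unless $d=me$ for an integer $m$. In that case it is the stack of pairs $(g,h)$, where $g:C\to D$ is a stable map of degree $m$ and $h\in\Aut g$ is such that $C/\langle h\rangle\to D$ has degree $1$. This stack depends only on $m$. On it, $L$ restricts to $\O(-\delta)$ and
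\[T-E=T_{M'_m}+R\pi_*g^*\xi.\]
Here $\xi=\varphi^*(T_{\P^4}-\O(5))-T_D$ for the first family, and $\xi=\varphi^*(T_{\P^1}+2\O(-1))-T_D$ for the second. In both cases $\xi$ has rank $2$ and degree $-2$, so $\xi=2[\O_D(-1)]$. The integral of $\beta$ therefore depends only on $m$, which proves \eqref{eq:universal}.

For the second family, $\kappa_d=1/d^3$ by the Aspinwall--Morrison formula \cite{AM93,Man95}. Also $\chi_1=1$, and $\chi_d=0$ for $d\geq2$ by Proposition~\ref{prop:acyclic}. This forces $b_m=\mu(m)/m^3$. For the first family, \eqref{eq:complex mirror} then gives $\chi_d=n_d$.
\end{proof}

\section{The signature}\label{sec:signature}
In this section $d$ is odd, so $\nu$ is even. Let $M_d^\R$ be the compact orbifold of real stable maps. Its tangent bundle $T^\R$ and the bundle $E^\R=E_d^\R$ are the real parts of $T=T_M$ and $E$. The isomorphism $\rho$ orients $T^\R\oplus E^\R$, so the Euler class $\eul(E^\R)$ can be integrated. The maps with irreducible domain are dense in $M_d^\R$ and form the image of the connected manifold $\mc R(\R)$. In particular, $M_d^\R$ is connected.

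\subsection{Comparing orientations}\label{sec:real orientation}
The group $\SO(2)$ acts on binary forms with generator $\partial_\theta=v\partial_u-u\partial_v$. Write $\Pi_j$ for the oriented real plane of weight $j$. For odd $a$, we have
\[S_a(\R)=\Pi_1\oplus\Pi_3\oplus\cdots\oplus\Pi_a.\]
This equality respects orientations: in the monomial basis, $\partial_\theta$ is tridiagonal with positive subdiagonal and negative superdiagonal entries. Similarly $\g_\R=\langle1,\partial_\theta\rangle\oplus\Pi_2$, and the sign relating this decomposition to our basis of $\g$ is independent of $d$.

\begin{lemma}\label{lem:PSW}
We have $\int_{M_d^\R}\eul(E_d^\R)=N_d^\R$.
\end{lemma}
\begin{proof}
By \cite[Theorem~3]{PSW08}, $N_d^{\mathrm{disk}}$ is the integral of the same Euler class over an \'etale double cover of $M_d^\R$, for a certain relative orientation. The cover is connected, since it has a dense subset parameterized by $\mc R(\R)$. So their orientation agrees with ours up to a sign.

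We compare the two at $\varphi=(\operatorname{Re}z^d,\operatorname{Im}z^d,0,0,0)$, where $z=u+iv$. This map is an isolated fixed point of the circle that rotates the first two coordinates. By \cite[Lemma~6]{PSW08}, with $\lambda'=0$, its term in the localization formula has sign $(-1)^{(d-1)/2}$ in their orientation.

In our orientation, let the circle act with weight $1$ on the domain and weight $d$ on the target. The Euler classes of $S_{5d}$, of the last three copies of $S_d$, and of $\Pi_2\subset\g_\R$ are positive. The first two copies of $S_d$ form $\bigoplus_j\Pi_j\otimes\R^2$. Each of the $(d-1)/2$ summands with $j<d$ has Euler class $j^2-d^2<0$. The remaining oriented plane is $(\Pi_d\otimes\R^2)/\langle\varphi,\partial_\theta\varphi\rangle$, and the sign of its weight is independent of $d$. For $d=1$, the tangent space is the last three copies of $S_1$ by Example~\ref{ex:lines}, and the total sign is positive. So our sign is also $(-1)^{(d-1)/2}$.
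\end{proof}

\subsection{A fixed point formula for the signature}
Let $\sigma$ be complex conjugation on $M(\C)$. Its fixed orbifold $M^\sigma$ consists of pairs $(x,\gamma)$, where $\gamma$ is an isomorphism from $\sigma x$ to $x$. Such a $\gamma$ acts antilinearly on $T_x$ and $E_x$, and $\gamma^2\in\Aut x$. Let $E^\gamma$ be the fixed subbundle of $E$. The locus $\gamma^2=1$ is $M^\R_d$. If $\gamma$ has order $2m$ with $m$ odd, then $\gamma=\sigma_0h$ for a real structure $\sigma_0=\gamma^m$ and a real automorphism $h=\gamma^{m+1}$ of order $m$.

Let $V$ be an oriented real vector bundle of even rank with an automorphism $h$ of odd order. Split it formally into oriented planes, with Euler classes $x_i$ and with $h$ acting by rotations $\zeta_i\in\C^\times$. Define
\[P_h(V)=\prod_i\big(y_i-y_i^{-1}\big),\qquad y_i=\zeta_i\exp(x_i).\]

\begin{prop}\label{prop:lefschetz}
The signature of $\I_d$ is a sum of integrals over the components $Y$ of $M^\sigma$. Each integrand is a multiple of $\eul(E^\gamma)$. If $\gamma=\sigma_0h$ as above, the integrand is
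\begin{equation}\label{eq:integrand}
\eul(TY)\,\frac{P_h(E^\R)}{P_h(T^\R)}.
\end{equation}
Here the factor $\eul(TY)$ of $P_h(T^\R)$ is cancelled formally, and orientations are matched by $\rho$.
\end{prop}
\begin{proof}
The argument applies to any relatively oriented bundle of rank $\nu$ on a smooth projective orbifold of even dimension $\nu$ over $\R$. Choose $\sigma$-invariant Hermitian metrics. The bundle
\[\mb S=\Lambda^{0,\bullet}\otimes\Lambda^\bullet E^\vee\otimes L\cong\Lambda^\bullet(T\oplus E^\vee)\otimes L\]
is the spinor bundle of the real bundle underlying $T\oplus E^\vee$, for the spin structure given by $\rho$. The kernel of $\bar\partial+\bar\partial^*$ on $\mb S$ is $H^*(M,\K_0)\otimes\C$.

Our pairing defines a conjugate-linear Hodge star on $\mb S$. After a change of signs depending only on the bidegree, it becomes an operator $J$ that commutes with Clifford multiplication. It then commutes with $\bar\partial+\bar\partial^*$, and $J^2=1$ because the real rank $4\nu$ is divisible by $8$. Let $\tau$ be the composite of $J$ with complex conjugation. This is a linear involution of the elliptic complex, covering $\sigma$. It sends bidegree $(p,q)$ to $(\nu-p,\nu-q)$. On real harmonic forms of the middle bidegree, the Serre pairing of $x$ with $Jx$ is definite. Hence the supertrace of $\tau$ is the signature, up to a sign depending only on $\nu$.

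Kawasaki's index theorem \cite{Kaw81}, applied to $M(\C)$ and to $M(\C)/\langle\sigma\rangle$, computes this supertrace as the integral over $M^\sigma$ of the Atiyah--Singer integrand \cite{AS68}
\[\eul(TY)\,\frac{\ch_\gamma(\mb S^+-\mb S^-)}{\ch_\gamma\Lambda_{-1}(T\otimes_\R\C)}.\]
The symbol is the restriction to $T$ of the spin Thom class of $T\oplus E^\vee$. The Thom isomorphism for the $\gamma$-fixed part shows that the integrand is a multiple of $\eul(E^\gamma)$.

Now let $\gamma=\sigma_0h$. The real bundle underlying $T\oplus E^\vee$ is $V\oplus iV$, where $V=T^\R\oplus E^\R$, and $\mb S=\Lambda^\bullet V\otimes\C$. Up to a constant, $\tau$ acts as the Clifford volume element of $iV$. Its product with the parity operator is, up to a constant, the volume element of $V$. This is the involution used in the $G$-signature theorem. So the numerator is a constant times $P_h(T^\R)P_h(E^\R)$ \cite[\S6]{AS68}. Since $\gamma$ acts by $h$ on $T^\R$ and by $-h$ on $iT^\R$, the denominator is
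\[\prod_i(1-y_i)(1-y_i^{-1})(1+y_i)(1+y_i^{-1})=(-1)^{\nu/2}P_h(T^\R)^2.\]
This proves \eqref{eq:integrand} up to a constant depending only on $\nu$. For $h=1$, the integral of \eqref{eq:integrand} is the real Euler number. For the tangent bundle of $\P^\nu$, a diagonal vector field shows that the signature and the real Euler number both equal $1$. So the constant is $1$.
\end{proof}

\subsection{Evaluating the twisted sectors}

\begin{prop}\label{prop:signature}
For odd $d$, the signature of $\I_d$ is $r_d$.
\end{prop}
\begin{proof}
By \eqref{eq:real mirror}, it suffices to show that the signature is $\sum_{m\mid d}\mu(m)m^{-2}N^\R_{d/m}$. We do this in three steps.

\emph{Step 1: the components that contribute.} Let $Y$ be a component of $M^\sigma$. The automorphism $\gamma$ induces a real structure on $C/\langle\gamma^2\rangle$. Stabilizing this quotient gives a map $p:Y\to M_e^\R$ for some $e$, and $E^\gamma=p^*E^\R_e$. The class $\eul(E^\R_e)$ has top degree. Its pullback therefore vanishes unless $p$ maps onto a connected component of $M_e^\R$.

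We may thus assume that, at some point of $Y$, the quotient has just one non-contracted component. Then $\gamma^2$ permutes the non-contracted components of $C$ transitively. An automorphism of a genus zero stable map is trivial if it is the identity on these components. It follows that the order of $\gamma^2$ is $m=d/e$. So $m$ and $e$ are odd, and $\gamma=\sigma_0h$. The case $m=1$ contributes $N_d^\R$ by Lemma~\ref{lem:PSW}. Fix $m>1$ from now on.

\emph{Step 2: reduction to one cover.} Choose a real embedding $\varphi:D=\P^1\to\P^4$ of degree $e$ that is a regular value of $p$. Let $\Phi$ be the fiber over $\varphi$, taken over all components with this $m$. It consists of real stable maps $g:C\to D$ of degree $m$, together with a real automorphism $h$ such that $C/\langle h\rangle\to D$ has degree $1$.

On $\Phi$, both $E^\gamma$ and the normal bundle of $\Phi$ in $Y$ are trivial of rank $5e+1$. Since $M_e^\R$ is connected, the total contribution is
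\begin{equation}\label{eq:fiber}
N_e^\R\int_\Phi\frac{\eul(T\Phi)}{P_1(T\Phi)}\,\frac{P_h(E^{\R,\mov})}{P_h(T^{\R,\mov})}.
\end{equation}
Rotations of $D$ act on $\Phi$. The integrand has an equivariant extension, because on $\Phi$ we have $E=\pi_*g^*\O_D(5e)$ and, by the normal and Euler sequences,
\[T=T_{M_m'}-\pi_*g^*T_D-\O+5\,\pi_*g^*\O_D(e).\]

Consider a fixed point of the rotations. The number of non-contracted components of $C$ is odd, so one of them is real. Since $h$ is real and transitive on them, they are all real. The real structure then fixes the leaves of the dual tree, so every node is real. But no real point of $D$ is fixed by the rotations. Hence $C$ is irreducible and $g=(\operatorname{Re}z^m,\operatorname{Im}z^m)$. The automorphism $h$ is $z\mapsto\zeta z$ for a primitive $m$-th root of unity $\zeta$. There is one fixed point for each $\zeta$, and its automorphism group has order $m$.

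\emph{Step 3: localization.} At these points $T^\R=S_d^5/\g_\R$ and $E^\R=S_{5d}$, with the orientations of Section~\ref{sec:real orientation}. For odd $a$, the $h$-fixed part of $S_{am}$ is the sum of the $\Pi_j$ with $m\mid j$. Pullback by $g$ identifies it with $S_a$ and preserves orientations. The plane $\Pi_2\subset\g_\R$ is moving. So the fixed part of $T^\R$ is
\[S_e^5/\langle1,\partial_\theta\rangle=T_\varphi M_e^\R\oplus\Pi_{2m},\]
and $T\Phi=\Pi_{2m}$ as an oriented plane.

Let $\theta$ be the equivariant Euler class of $\Pi_1$. Put $y=\zeta\exp\theta$ and $[j]=y^j-y^{-j}$. Let $G_a$ be the product of $[j]$ over the odd $j$ with $0<j\leq am$ and $m\nmid j$. By the localization formula, the integral in \eqref{eq:fiber} is
\begin{equation}\label{eq:limit}
\lim_{\theta\to0}\ \frac1m\sum_\zeta\frac{[2]}{[2m]}\cdot\frac{G_{5e}}{G_e^5}.
\end{equation}
The indices occurring in $G_a$ are the numbers $|j+2ml|$, where $j$ is odd, $0<j<m$ and $|l|\leq(a-1)/2$. The factors for $l$ and $-l$ satisfy $[j+2ml]\,[j-2ml]=[j]^2+O(\theta^2)$. Therefore
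\[G_a=\prod_{\substack{0<j<m\\ j\text{ odd}}}(-1)^{(a-1)/2}\,[j]^a\cdot\big(1+O(\theta^2)\big).\]
Since $\frac{5e-1}2-5\cdot\frac{e-1}2=2$, we get $G_{5e}/G_e^5=1+O(\theta^2)$. Finally,
\[[2m]=4m\theta+O(\theta^3),\qquad\sum_\zeta[2]=\mu(m)\big(\exp(2\theta)-\exp(-2\theta)\big).\]
So \eqref{eq:limit} equals $\mu(m)/m^2$.
\end{proof}

\section{The rank and signature determine the count}\label{sec:torsion}
Proposition~\ref{prop:signature} determines the class of $\I_d$ in $\W(\Q)$ only up to torsion. The following theorem removes the ambiguity. We first deduce it, and the two theorems of the introduction, from four statements proved afterwards.

\begin{thm}\label{thm:no torsion}
For odd $d$, the class of $\I_d$ in $\W(\Q)$ is an integer multiple of $\langle1\rangle$.
\end{thm}
\begin{proof}
The group $\SL_5$ acts on $M$, $E$ and $L$ over $\Q$. It preserves $\rho$, since it has no non-trivial characters. So it preserves the Serre pairing $b$ on $V=H^*(M,\K_0)$.

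Let $w\in\SL_5$ exchange $x_0$ with $x_1$ and $x_2$ with $x_3$. It inverts the torus
\[\T^2=\{\operatorname{diag}(t_1,t_1^{-1},t_2,t_2^{-1},1)\}.\]
Let $\T\to\T^2$ be a general one-parameter subgroup, so that both groups have the same fixed locus $Z\subset M$. Put $b_w(x,y)=b(x,wy)$. This pairing is graded symmetric, and the $\T$-weight spaces of $V$ are orthogonal for it. We will show the following.
\begin{enumerate}[(i)]
\item The forms $b$ and $b_w$ have the same Witt class (Lemma~\ref{lem:twist}).
\item In each weight, the class of $b_w$ is that of a form on $H^*(Z,\K_0\otimes\mc N_+)$ which pairs each component of $Z$ with its image under $w$ (Proposition~\ref{prop:localization}).
\item The components preserved by $w$ lie in certain open and closed substacks $Z_{i,m}$ (Lemma~\ref{lem:stable components}).
\item In each weight, $Z_{i,m}$ contributes an integer multiple of $\langle1\rangle$ (Proposition~\ref{prop:permutation}).
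\end{enumerate}
A pair of components exchanged by $w$ contributes a hyperbolic form. Summing over the finitely many weights of $V$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The rank of $\I_d$ is $n_d$ by Proposition~\ref{prop:rank}. Its Witt class is $r_d\langle1\rangle$, by \eqref{eq:even} for even $d$, and by Theorem~\ref{thm:no torsion} and Proposition~\ref{prop:signature} for odd $d$. These two facts determine $\I_d$, and $\I_d(X)$ is its image in $\GW(k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Suppose first that $\operatorname{char}k=0$. Over $\bar k$, each component of the zero locus of $\sigma_F$ is either an immersed curve of degree $d$ or a space of covers as in Corollary~\ref{cor:covers}. The covers contribute no cohomology, and this can be checked over $\bar k$. So the sum in the statement equals $\I_d(X)$, and Theorem~\ref{thm:main} applies.

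In positive characteristic, let $\Lambda$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$. Lift $F$ to $\Lambda$. We claim that the generic fiber is $d$-rigid. By properness, any stable map to it extends over a complete discrete valuation ring $\Lambda'$ dominating $\Lambda$, with algebraically closed residue field. Its reduction has the form $\varphi\circ g$, where $\varphi$ is an immersion with $N_\varphi\cong\O(-1)^{\oplus2}$. Since $N_\varphi$ has no cohomology, $\varphi$ lifts to an immersion $\tilde\varphi$ over $\Lambda'$ with the same normal bundle. Since $H^0(g^*N_\varphi)=0$, the stable map factors through $\tilde\varphi$ modulo each power of the maximal ideal, and hence over $\Lambda'$. This proves the claim.

The same argument shows that the degree $d$ curves on the two fibers are the fibers of one finite \'etale $\Lambda$-scheme $B$. The Jacobian $\alpha$ is a unit on $B$. Thus $\Tr_{B/\Lambda}\langle\alpha\rangle$ is a unimodular form over $\Lambda$. By the first case, it has rank $n_d$ and generic Witt class $r_d\langle1\rangle$. The map $\W(\Lambda)\to\W(\operatorname{Frac}\Lambda)$ is injective \cite[Ch.~IV, \S3]{MH73}. Reducing modulo the maximal ideal gives the result.
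\end{proof}

For the rest of the section, $d$ is odd and we keep the notation from the proof of Theorem~\ref{thm:no torsion}.

\subsection{Localizing the twisted form}

\begin{lemma}\label{lem:twist}
The forms $b$ and $b_w$ on $V$ have the same class in $\W(\Q)$.
\end{lemma}
\begin{proof}
The matrix $w$ is diagonalizable over $\Q$, so it lies in a split torus $\T'\subset\SL_5$. Both forms are $\T'$-invariant. Each of them pairs a non-zero weight of $\T'$ with its negative, and so is Witt equivalent to its restriction to $V^{\T'}$. On this subspace $w$ acts trivially.
\end{proof}

We use the notation of Section~\ref{sec:cells}, with the embedding in $\P(W)$ also equivariant for $w$. There is a natural perfect pairing $\mc N_+\otimes\mc N_-\to\det N[-\rk N]$. In coordinates, it multiplies Laurent monomials and takes the residue. We also have $\omega_M|_Z\otimes\det N=\omega_Z$. So Serre duality on $Z$ pairs $H^*(Z,\K_0\otimes\mc N_+)$ with $H^*(Z,\K_0\otimes\mc N_-)$. The involution $w$ exchanges these two spaces. Composing with $w$ gives a pairing on the first space that is perfect in each weight. We again call it $b_w$.

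\begin{prop}\label{prop:localization}
For each weight $a$, we have
\[[V_a,b_w]=[H^*(Z,\K_0\otimes\mc N_+)_a,b_w]\quad\text{in }\GW(\Q).\]
\end{prop}
\begin{proof}
We apply Lemma~\ref{lem:filtered} to the two spectral sequences of Lemma~\ref{lem:cells}. Compute cohomology and cup products with Godement resolutions. All the induced pairings are graded symmetric, because the cup product is graded commutative and $w$ is an involution preserving the trace.

The involution $w$ carries $S^+_{\geq c'}$ to $S^-_{\leq-c'}$. Let $x$ be supported on $S^+_{\geq c}$ and $y$ on $S^+_{\geq c'}$. Then $x\cup wy$ is supported on $S^+_{\geq c}\cap S^-_{\leq-c'}$, which is empty for $c+c'>0$. So $b_w$ respects the filtration by supports. The pairing on the first page is given by the cup product
\[H^*_{S_c^+}(\K_0)\otimes H^*_{S_c^-}(\K_0)\to H^\nu_Z(M,\omega_M)\to\Q.\]

On local cohomology sheaves, this product is multiplication of Laurent monomials. Define the order along $S_c^-$ by exchanging the roles of $x_+$ and $x_-$. Then $w$ preserves orders. The product of monomials of orders $p$ and $q$ has total degree $p+q-\rk N$. The local cohomology sheaf of $\omega_M$ along $Z$ has no monomials of total degree greater than $-\rk N$, and those of degree $-\rk N$ form the subsheaf $\omega_Z$. On this subsheaf the trace of $M$ restricts to the trace of $Z$.

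Hence the pairing also respects the filtration by order, and on the first page it is the pairing defined before the proposition. That pairing is perfect in each weight. Lemma~\ref{lem:filtered} applies to the first spectral sequence, and then to the second.
\end{proof}

\subsection{The components preserved by the involution}
Let $p_0,\dots,p_4$ be the coordinate points. Let $\ell_1$ be the line through $p_0,p_1$ and $\ell_2$ the line through $p_2,p_3$. The irreducible $\T^2$-invariant curves are the coordinate lines, the conics $x_0x_1=cx_4^2$ in the plane spanned by $\ell_1$ and $p_4$, and the analogous conics for $\ell_2$.

For $i=1,2$ and odd $m\leq d$, define $Z_{i,m}\subset Z$ as follows. Its points are the fixed maps consisting of an $m$-fold cover of $\ell_i$, totally ramified over the two fixed points, with a subcurve of degree $e=(d-m)/2$ attached at each ramification point. If $e=0$, nothing is attached.

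\begin{lemma}\label{lem:stable components}
The substacks $Z_{i,m}$ are disjoint, and open and closed in $Z$. Every connected component of $Z$ preserved by $w$ lies in one of them.
\end{lemma}
\begin{proof}
Direct each edge of the dual tree of a stable map towards the side of larger degree. There are no ties, since $d$ is odd, and each vertex has at most one outgoing edge. So there is a unique \emph{central} component, all of whose branches have degree less than $d/2$. For a point of $Z_{i,m}$, it is the $m$-fold cover. This shows that the $Z_{i,m}$ are disjoint and closed.

They are also open in $Z$. The central cover has no invariant deformations, since $m$ is odd. The two nodes cannot be smoothed invariantly, since the weights of $p_0,\dots,p_3$ are the vertices of the weight polygon of $\T^2$.

Every geometric component of $Z$ contains a component of the fixed locus of the full diagonal torus, and hence a rational point. So the components of $Z$ are geometrically connected. Consider the generic map in a component preserved by $w$. Its discrete invariants are symmetric under $w$.

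Suppose that the central component is contracted. It must map to $p_4$. Each branch leaving the maximal contracted subcurve containing it starts along a line $p_4p_j$. By symmetry, the total degree of the branches is the same for $j=0$ and $j=1$, and also for $j=2$ and $j=3$. This makes $d$ even, which is a contradiction.

So the central component covers an invariant curve whose two fixed points are exchanged by $w$. Its two branches have the same degree $e$. Its own degree $d-2e$ is odd, so its image is $\ell_1$ or $\ell_2$ and is not a conic.
\end{proof}

\begin{prop}\label{prop:permutation}
In each weight, the class of $b_w$ on $H^*(Z_{i,m},\K_0\otimes\mc N_+)$ in $\W(\Q)$ is an integer multiple of $\langle1\rangle$.
\end{prop}
\begin{proof}
We take $i=1$; the case $i=2$ is the same. Let $\varphi_0=(u^m,v^m,0,0,0)$ be the central cover. Assume first that $e>0$.

\emph{Step 1: splitting the bundles.} Let $\mc Y$ be the stack over $\Z$ of one-pointed genus zero stable maps of degree $e$ that send the marked point to $p_0$. It is smooth and proper, with geometrically connected generic fiber. Define $\iota:\mc Y\times\mc Y\to M$ by attaching $y_1$ to $\varphi_0$ at $(1:0)$ and $wy_2$ at $(0:1)$. Then $w$ acts by exchanging the two factors and exchanging $u$ with $v$. If $Y$ is the fixed locus in $\mc Y_\Q$, we have
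\[Z_{1,m}\cong B\mu_m\times Y\times Y.\]

The normalization sequence at the two nodes gives the following descriptions. They hold over $\Z$ and are compatible with $w$, $\T$ and $\mu_m$.
\begin{itemize}
\item We have $\iota^*E=S_{5m}\oplus(E_1\boxplus E_1)$, where $E_1$ consists of the sections vanishing at the marked point. To split off $S_{5m}$, extend $u^{5m}$ and $v^{5m}$ as $x_0^5$ and $x_1^5$, and extend the other monomials by zero.
\item We have $\iota^*L=L_1\boxtimes L_1$ for a line bundle $L_1$ on $\mc Y$, up to a constant line.
\item The complex $\iota^*T_M$ is filtered, with associated graded $T_0\oplus(T_1\boxplus T_1)$. Here $T_1$ is the sum of $T_{\mc Y}$ and the line that smooths the node. The complex
\[T_0=[\Z\, u\partial_u\oplus\Z\to S_m^5]\]
describes the deformations of $\varphi_0$ as a two-pointed map.
\end{itemize}

\emph{Step 2: the orientation.} The differential of $T_0$ has image spanned by $(mu^m,0,0,0,0)$ and $(u^m,v^m,0,0,0)$. This has index $m$ in the span of the two monomial vectors involved. The other monomial vectors form a basis of $N_0=T_0\otimes\Q$. They have non-zero weights and are permuted by $w$. Their wedge product differs from a generator of $\det T_0$ by a factor $\pm m^{\pm1}$.

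Restrict $\iota^*\rho$ to $\mc Y\times\{y\}$, where $y$ is the $\Z$-point $(u^e,v^e,0,0,0)$ marked at $(1:0)$. This gives an isomorphism $\rho_1:L_1^{\otimes2}\to\det T_1^\vee\otimes\det E_1$ over $\Z$. The only units on $\mc Y\times\mc Y$ are $\pm1$. In the monomial bases of $N_0$ and $S_{5m}$, we therefore have
\[\iota^*\rho=\pm m^{\pm1}\,\rho_1\boxtimes\rho_1.\]
On the other hand, the trace of $Z_{1,m}$ is $1/m$ times the trace of $Y\times Y$. These two powers of $m$ multiply to a square, so we may discard both.

\emph{Step 3: a basis.} The filtration of $N$ from Step 1 induces filtrations on $\mc N_+$ and $\mc N_-$ that are compatible with their pairing. By Lemma~\ref{lem:filtered}, we may replace $N$ by its associated graded. The K\"unneth formula then identifies our space with
\[(U_0\otimes U_1\otimes U_2)^{\mu_m}.\]
Here $U_0$ is the tensor product of $\Lambda^\bullet S_{5m}^\vee$ with the space $\mc N_+$ formed from $N_0$. The spaces $U_1$ and $U_2$ are the cohomology groups of the corresponding complexes on the two copies of $Y$. In all three spaces, the weights are bounded above and the weight spaces are finite-dimensional.

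The involution $w$ exchanges the two copies of $Y$. So $w$, $\rho_1$ and Serre duality on $Y$ define a pairing $(\ ,\ )$ between $U_1$ and $U_2$ that matches their weight spaces perfectly. For homogeneous elements we have
\[b_w(x\otimes y_1\otimes y_2,\ x'\otimes y_1'\otimes y_2')=\pm\,b_0(x,x')\,(y_1,y_2')\,(y_1',y_2),\]
where $b_0$ is the pairing on $U_0$.

The space $U_0$ has a basis of products of exterior monomials and Laurent monomials. The involution $w$ permutes the variables, so the Gram matrix of $b_0$ in this basis is a signed permutation matrix. Choose any homogeneous basis of $U_1$, and take the dual basis of $U_2$. In the product basis, the Gram matrix of $b_w$ is again a signed permutation matrix. The $\mu_m$-invariant part of a given weight and degree is spanned by a subset of this basis. A symmetric signed permutation matrix is an orthogonal sum of forms $\langle\pm1\rangle$ and hyperbolic planes. This proves the proposition for $e>0$.

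If $e=0$, then $Z_{1,d}=B\mu_d$ and only $U_0$ occurs. Now $T_0=[\g\to S_d^5]$. The image of $\g$ has index $d^3$ in the span of four monomial vectors, and the trace is $1/d$. The powers of $d$ again multiply to a square, and Step 3 applies as before.
\end{proof}

\end{document}
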